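\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbH}{\mathbb H}
\newcommand{\bbU}{\mathbb U}
\newcommand{\bE}{\mathbf E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dbl}{d_{\mathrm{bL}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}

\title[Kinetic limit and thermalization on Erd\H os-R\'enyi graphs]{A Law of Large Numbers at kinetic times and thermalization for Hamiltonian spins on Erd\H os-R\'enyi graphs}
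\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $n$ classical spins with $q$ internal levels that interact along the edges of an Erd\H os-R\'enyi graph of diverging mean degree $d$. The evolution is an autonomous Hamiltonian flow, with no noise. The known Laws of Large Numbers on such graphs say that the graph may be replaced by the complete one. We reach the longer time scale on which this fails, and we prove that the empirical measure then converges to the solution of an irreversible nonlinear kinetic equation of Landau type. The convergence holds for arbitrarily large kinetic times, from deterministic initial data that may be far from equilibrium. For $q\ge3$ we also prove that the solution converges to the Gibbs state selected by the conserved quantities. The results cover couplings $d^{-\alpha}$ with $1/2<\alpha<7/13$ and degrees up to $(\log n)^{9/5}$.
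\end{abstract}

\maketitle

\section{Introduction}

\subsection{Notations, the model and the main question}
Units that interact along the edges of an Erd\H os-R\'enyi (ER) graph of large degree behave, on bounded time intervals, as if they all interacted with each other. This was proved in \cite{DGL} for independent initial data, and by Coppini, Dietert and Giacomin \cite{CDG} for deterministic data whose empirical measure converges. One of the open problems singled out in the introduction of \cite{CDG} is to let the time grow with the size of the system.

The problem is sharpest for Hamiltonian systems. Their mean field limit is a reversible Vlasov equation, with infinitely many stationary solutions. Kinetic theory predicts that, over long times, the fluctuations neglected by this equation add up to an irreversible collision term, which drives the system to thermal equilibrium. We prove both parts of this prediction for a spin system on an ER graph.

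Let $\xi=\{\xi_{i,j}\}$ be the adjacency matrix of an undirected ER graph on $\{1,\dots,n\}$ with edge probability $p_n$, and set $d:=np_n$. Its law is $\bbP$, and it is the only source of randomness.

Fix $q\ge2$. Let $\bbH$ be the space of Hermitian $q\times q$ matrices, with the Hilbert-Schmidt norm $|\cdot|$. Let $\Pi$ be the orthogonal projection on the subspace $\bbH_0$ of matrices with zero diagonal. A \emph{spin} is a point of the compact manifold $\cO\subset\bbH$ of rank one orthogonal projectors. Vertex $i$ carries a spin $\rho^i$ and a fixed vector of \emph{levels} $E^i\in\R^q$, viewed as a diagonal matrix. The dynamics is
\begin{equation}\label{eq:dyn}
\dot\rho^i\,=\,-\ii\Big[E^i+\eps\sum_{j=1}^n\xi_{i,j}\Pi\rho^j,\ \rho^i\Big],\qquad i=1,\dots,n,
\end{equation}
with $\eps=\eps_n>0$. This is the time reversible flow of the Hamiltonian
\[
\sum_i\tr(E^i\rho^i)+\eps\sum_{i<j}\xi_{i,j}\tr(\Pi\rho^i\,\Pi\rho^j).
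\]
For $q=2$ the manifold $\cO$ is a sphere, and \eqref{eq:dyn} is the classical XY model in an inhomogeneous field. For general $q$ it is the classical $SU(q)$ exchange model. The differences $\omega_{ab}(E):=E_a-E_b$ play the role of the natural frequencies of the Kuramoto model.

The \emph{populations} $x_a:=\rho_{aa}$ of a spin form a point $x$ of the simplex $\Sigma$. The group $\bbU$ of diagonal unitary matrices acts on $\cO$ by conjugation. We call \emph{invariant} the functions and measures that it preserves, and we identify them with functions and measures on $\Sigma$. In this way the uniform probability $\dd\rho$ on $\cO$ corresponds to the uniform probability $\dd x$ on $\Sigma$. The action of $\bbU$ on all the spins at once is a symmetry of \eqref{eq:dyn}, so $\sum_ix^i$ is conserved.

\subsection{What this paper does}
Suppose that the spins are initially distributed according to an invariant law. Then the mean of $\Pi\rho$ vanishes, and the Vlasov equation predicts that the populations never move. On the graph, however, each spin feels a field of size
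\begin{equation}\label{eq:lambda}
\lambda\,:=\,\eps\sqrt d .
\end{equation}
If this field acts as a noise, the populations should move on the \emph{kinetic} time scale $\lambda^{-2}$. We therefore study, for $\lambda\to0$,
\[
\mu^n_\tau\,:=\,\frac1n\sum_{i=1}^n\delta_{(E^i,\,x^i(\tau/\lambda^2))},\qquad\tau\ge0 .
\]

A spin interacts at all times with the same neighbors, so no fresh randomness ever enters the system. The free motion is quasi-periodic and provides no mixing. Moreover the neighbors react to the spin, and this reaction contributes at the same order as the noise. We have to show that the correlations of the field and the memory of the reaction remain short ranged during the whole kinetic evolution.

\section{Main results}

Let $g\in C^\infty_c(\R^q)$ be a probability density. Let $f_0$ be smooth and positive on $\R^q\times\Sigma$, with $\int f_0(E,x)\dd x=1$. Set $\pi_0:=g(E)f_0(E,x)\dd E\dd\rho$. We assume that the initial data $(E^i,\rho^i(0))\in\supp g\times\cO$, which may depend on $n$, are deterministic and that, for some $\delta>0$ and all large $n$,
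\begin{equation}\label{eq:init}
\dbl\Big(\frac1n\sum_{i=1}^n\delta_{(E^i,\rho^i(0))},\ \pi_0\Big)\,\le\,n^{-\delta}.
\end{equation}
Here $\dbl$ is the bounded Lipschitz distance. Almost every independent sample from $\pi_0$ satisfies \eqref{eq:init}, but no independence is required. The scaling assumptions are
\begin{equation}\label{eq:scaling}
\lambda\to0,\qquad\lambda^{26}d\to\infty,\qquad\lambda^{-1}\sqrt d\,\log d=o(\log n).
\end{equation}
They hold if $\eps=d^{-\alpha}$ with $1/2<\alpha<7/13$, $d\to\infty$ and $d\le(\log n)^{9/5}$. This range includes connected graphs.

Write $\partial_{ab}:=\partial_{x_a}-\partial_{x_b}$. The limit equation, for the density $f=f_\tau(E,x)$ of the populations given the levels, is
\begin{equation}\label{eq:landau}
\begin{split}
\partial_\tau f=2\pi\sum_{a<b}\partial_{ab}\iint&\delta\big(\omega_{ab}(E)-\omega_{ab}(E')\big)\,x_ax_b\,x'_ax'_b\\
&\times\big(f'\,\partial_{ab}f-f\,\partial'_{ab}f'\big)\,g(E')\dd E'\dd x',
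\end{split}
\end{equation}
where $f'=f_\tau(E',x')$. It has the structure of the Landau equation, with collisions between resonant spins. It is also a McKean-Vlasov equation. To see this, let $\nu$ run over the triples $ab1$ and $ab2$ with $a<b$, put $\omega_\nu:=\omega_{ab}$, and define
\begin{gather*}
m_{ab1}:=x_ax_b,\qquad L_{ab1}\varphi:=\partial_{ab}(x_ax_b\,\partial_{ab}\varphi),\\
m_{ab2}:=x_a-x_b,\qquad L_{ab2}\varphi:=x_ax_b\,\partial_{ab}\varphi,\\
\cT_\nu M(\omega):=2\pi\int\delta\big(\omega-\omega_\nu(E')\big)M(E')g(E')\dd E' .
\end{gather*}
With $\la f_\tau,\varphi\ra(E):=\int\varphi(x)f_\tau(E,x)\dd x$, equation \eqref{eq:landau} reads
\begin{equation}\label{eq:weak}
\partial_\tau\la f_\tau,\varphi\ra=\sum_\nu A_\nu\big(\tau,\omega_\nu(E)\big)\la f_\tau,L_\nu\varphi\ra,\qquad A_\nu(\tau,\cdot):=\cT_\nu\la f_\tau,m_\nu\ra .
\end{equation}
A \emph{solution} is a measurable family of probabilities $f_\tau(E,\cdot)$ that satisfies \eqref{eq:weak}, in integrated form, for every $E$ and every invariant $\varphi\in C^\infty(\cO)$.

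\begin{theorem}\label{th:LLN}
Equation \eqref{eq:landau} has a unique solution starting from $f_0$, and it is global. Set $\mu_\tau:=g(E)f_\tau(E,x)\dd E\dd x$. If \eqref{eq:init} and \eqref{eq:scaling} hold, then for every $T>0$
\[
\lim_{n\to\infty}\ \sup_{\tau\in[0,T]}\dbl(\mu^n_\tau,\mu_\tau)\,=\,0\qquad\text{in $\bbP$-probability}.
\]
\end{theorem}

\begin{rem}
The evolution is entirely due to the graph. If $\xi_{i,j}$ is replaced by its mean $p_n$, then Gronwall's lemma amplifies the error \eqref{eq:init} by at most $\exp(C\sqrt d/\lambda)=n^{o(1)}$ up to time $T/\lambda^2$. For this annealed system $\mu^n_\tau$ therefore tends to $\mu_0$ for every $\tau$. Note also that a change of the time unit turns \eqref{eq:dyn} into a system with the normalization $1/(np_n)$ of \cite{CDG}, and with frequencies of size $1/(\lambda\sqrt d)$.
\end{rem}

\subsection{Thermalization}
At weak coupling, the Gibbs states built from the energy and the total populations have the one-spin laws
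\[
\mu^{\beta,\gamma}\,:=\,g(E)\,\frac{\exp(-\beta E\cdot x+\gamma\cdot x)}{Z_{\beta,\gamma}(E)}\dd E\dd x,\qquad\beta\in\R,\ \gamma\in\R^q,
\]
where $Z_{\beta,\gamma}(E)$ normalizes the integral in $x$.

\begin{theorem}\label{th:gibbs}
Assume that $q\ge3$ and that $\{g>0\}$ is convex. Exactly one of the measures $\mu^{\beta,\gamma}$ gives to $E\cdot x$ and to $x$ the same means as $\mu_0$, and $\mu_\tau$ converges weakly to it as $\tau\to\infty$. Hence, under \eqref{eq:init} and \eqref{eq:scaling}, for every $r>0$
\[
\lim_{\tau\to\infty}\ \limsup_{n\to\infty}\ \bbP\big(\dbl(\mu^n_\tau,\mu^{\beta,\gamma})>r\big)\,=\,0 .
\]
\end{theorem}

The condition $q\ge3$ is needed: for $q=2$, spins with different frequencies do not interact in \eqref{eq:landau}.

\begin{rem}
Three cases are not covered. The first is $\eps=1/d$ with a fixed spread of frequencies. There a spin has only a bounded number of resonant neighbors at the kinetic time, and we do not expect a diffusive limit. The second is that of degrees polynomial in $n$. The third is that of units whose free frequencies depend on their actions, such as Newtonian particles. In particular we do not derive the Landau or Lenard-Balescu equations of plasma physics. The exponent $26$ has not been optimized.
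\end{rem}

\subsection{Related literature}
The finite time theory on ER graphs is developed in \cite{DGL,CDG,OR}. On longer times, Coppini \cite{Cop} shows that the stochastic Kuramoto model on such graphs stays close to the stable stationary states of the mean field equation. For bounded degrees and finite times, the limit is a dynamics on a Galton-Watson tree \cite{LRW,ORS}. We use a quantitative form of this reduction.

For Hamiltonian particles on the complete graph, Duerinckx and Saint-Raymond \cite{DSR} justify the Lenard-Balescu correction on times much shorter than the kinetic one. Kinetic equations for long range spin systems are obtained formally in \cite{BG,FBC}. The recent results on singular forces \cite{DJ,HL} concern the Vlasov time scale.

Nonlinear kinetic equations have been derived for long kinetic times by Deng and Hani \cite{DH} for the nonlinear Schr\"odinger equation, and by Deng, Hani and Ma \cite{DHM} for hard spheres. These works use diagrammatic expansions. A wave model with random matrix couplings is treated in \cite{DGH}, for times short of the kinetic one. Diffusions for the energies of weakly coupled units are derived in \cite{LO} with a conservative noise, and in \cite{DL} for units that are already chaotic. We know of no earlier published derivation, on the kinetic time scale, of an equation of Landau type for a noiseless Hamiltonian system on a random graph.

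Several ingredients of our proof are classical. Replacing the neighbors of a spin by a Gaussian field and a retarded reaction is the idea of dynamical mean field theory \cite{SZ}. The Gaussian replacement is done by Lindeberg's method, and Lemma~\ref{lem:aver} is an averaging argument in the manner of Khasminskii \cite{Kha}. The main new step is Lemma~\ref{lem:decay}: the decay of the correlation and response kernels passes from the neighbors to the spin with no loss in the exponent. It can therefore be iterated through a diverging number of generations.

Section~\ref{sec:LLN} proves Theorem~\ref{th:LLN} and Section~\ref{sec:gibbs} proves Theorem~\ref{th:gibbs}.

\section{The Law of Large Numbers: proof}\label{sec:LLN}

We fix $T$ and set $t_*:=T/\lambda^2$ and $\Delta:=\{(t,s):0\le s\le t\le t_*\}$. Constants $C,c$ may depend on $q,T,g,f_0$ and on the constant $B$ introduced below, but not on $n$ or on the index $k$. We often use $|[u,v]|\le2|u||v|$. Five lemmas lead to Proposition~\ref{prop:tree}, which is the result on a tree. The theorem is then deduced from it.

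\subsection{The limit equation}
For $a\neq b$ define complex vector fields $V_{ab}=\overline{V_{ba}}$ on $\cO$ as follows: for $v\in\bbH_0$, the derivative of $\varphi$ in the direction $-\ii[v,\rho]$ is $\sum_{a\ne b}v_{ab}V_{ab}\varphi$. One computes $V_{ab}\rho_{ab}=\ii(x_a-x_b)$ and, for invariant $\varphi$, $V_{ab}\varphi=-\ii\rho_{ba}\partial_{ab}\varphi$. Since $|\rho_{ab}|^2=x_ax_b$, on invariant functions we have
\begin{equation}\label{eq:VL}
L_{ab1}=V_{ba}V_{ab}=V_{ab}V_{ba},\qquad L_{ab2}=\ii\rho_{ab}V_{ab}.
\end{equation}

Let $A_\nu(\tau)$ be bounded measurable coefficients with $A_{ab1}\ge0$. Then $\sum_\nu A_\nu L_\nu$ is the restriction to invariant functions of
\[
\sum_{a<b}A_{ab1}\big((\re V_{ab})^2+(\im V_{ab})^2\big)+A_{ab2}\re(\ii\rho_{ab}V_{ab}).
\]
This operator commutes with $\bbU$ and generates a stochastic flow of diffeomorphisms of $\cO$ \cite{Kun}. Its backward propagator satisfies
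\begin{equation}\label{eq:P}
\|P_{\tau',\tau}\varphi\|_{C^j(\cO)}\le C_j\|\varphi\|_{C^j(\cO)},\qquad0\le\tau'\le\tau\le T,
\end{equation}
where $C_j$ depends on the coefficients only through their supremum.

Set $f^0_\tau:=f_0$. Given $f^k$, put
\[
M^k_\nu(\tau,E):=\la f^k_\tau,m_\nu\ra(E),\qquad A^k_\nu(\tau,\cdot):=\cT_\nu M^k_\nu(\tau,\cdot),
\]
and let $f^{k+1}$ solve the linear equation with coefficients $A^k_\nu(\tau,\omega_\nu(E))$ and initial datum $f_0$.

\begin{lemma}\label{lem:picard}
The functions $gM^k_\nu(\tau,\cdot)$ are bounded in $C^5$, uniformly in $k$ and $\tau\le T$. Equation \eqref{eq:landau} has a unique solution $f$, and $f_\tau(E,\cdot)$ is a smooth positive function on $\cO$. For smooth invariant $\varphi$, $\la f^k_\tau,\varphi\ra\to\la f_\tau,\varphi\ra$ uniformly in $E$ and $\tau\le T$.
\end{lemma}

\begin{proof}
Since $g\in C_c^\infty$, we have
\begin{equation}\label{eq:T}
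\|\cT_\nu M\|_\infty\le C\sup_{\supp g}|M| .
\end{equation}
So the coefficients are bounded a priori and \eqref{eq:P} applies. By Duhamel's formula, two solutions of the linear equation with the same initial datum and with coefficients $A$ and $\tilde A$ satisfy
\[
|\la f_\tau-\tilde f_\tau,\varphi\ra|\le C\|\varphi\|_{C^2}\int_0^\tau\max_\nu|A_\nu-\tilde A_\nu|\dd\tau' .
\]
Taking $\varphi=m_\nu$ and using \eqref{eq:T} gives the convergence of the iteration and the uniqueness. The density is the expectation of the image of $f_0$ under the stochastic flow, so it is smooth and positive.

Duhamel's formula also writes an $E$-derivative of order $j$ of $M^{k+1}_\nu$ as a finite sum of time ordered integrals of products of derivatives of the $A^k_{\nu'}$. The weights are bounded by \eqref{eq:P}, and the derivatives of order $j$ enter linearly. Taking norms on a ball that contains $\supp g$, we get
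\[
\|M^{k+1}(\tau)\|_{C^j}\le C_j'\Big(1+\int_0^\tau\|M^k(\tau')\|_{C^j}\dd\tau'\Big),
\]
where $C'_j$ depends on the bound of order $j-1$. Induction on $j$ and $k$ concludes.
\end{proof}

\subsection{One spin with memory}
Let $u\in L^1([0,t_*];\bbH_0)$ and $Q\in L^1(\Delta;\mathrm{End}\,\bbH_0)$. Consider
\begin{equation}\label{eq:one}
\dot\rho=-\ii[E+h,\rho],\qquad h(t)=u(t)+\int_0^tQ(t,s)\Pi\rho(s)\dd s .
\end{equation}
The derivative of $\rho(t)$ with respect to $u$ has a kernel $\chi(t,s):\bbH_0\to\bbH$, the \emph{response}. The function $y(t)=\chi(t,s)v$ solves, for $t\ge s$,
\begin{equation}\label{eq:lin}
\dot y=-\ii[E+h,y]-\ii\Big[\int_s^tQ(t,t')\Pi y(t')\dd t',\ \rho\Big]+w,
\end{equation}
with $w=0$ and $y(s)=-\ii[v,\rho(s)]$.

\begin{lemma}\label{lem:smooth}
Every solution of \eqref{eq:lin} satisfies
\begin{equation}\label{eq:gron}
\sup_t|y(t)|\le e^{2\|Q\|_1}\big(|y(s)|+\|w\|_1\big).
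\end{equation}
The quantities $\rho(t)$ and $\chi(t,s)$ are smooth functions of $(u,Q)\in L^1\times L^1$. Their derivatives of order $j$ are bounded in terms of $j$ and $\|Q\|_1$ only.
\end{lemma}

\begin{proof}
The first term on the right of \eqref{eq:lin} is orthogonal to $y$, so \eqref{eq:gron} follows from Gronwall's lemma. Every derivative of $\rho$ or $\chi$ in $(u,Q)$ solves \eqref{eq:lin}. Its source is a sum of commutators built from lower order derivatives, from $Q$ and from the directions of differentiation. The undifferentiated field $E+h$ does not occur in the source. By induction, each commutator has one entry bounded in $L^1$ and the other bounded in $L^\infty$, and \eqref{eq:gron} applies.
\end{proof}

These derivatives are bounded multilinear forms on $L^1$ spaces, so they are given by bounded kernels.

We call \emph{environment} a family $\kappa=(\kappa_\nu)$ of continuous complex functions on $\Delta$ such that each $\kappa_{ab1}$ is a covariance function with $\kappa_{ab1}(t,t)\le1$. It defines an $\bbH_0$-valued process $\zeta$ and a kernel $R$. The entries $\zeta_{ab}$, $a<b$, are independent centered circular Gaussian processes, and
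\begin{equation}\label{eq:env}
\bE\,\zeta_{ab}(t)\overline{\zeta_{ab}(s)}=\kappa_{ab1}(t,s),\qquad(R(t,s)v)_{ab}=\ii\,\kappa_{ab2}(t,s)\,v_{ab}.
\end{equation}
The \emph{Gaussian spin} is the solution of \eqref{eq:one} with $u=\lambda\zeta$ and $Q=\lambda^2R$, where $(E,\rho(0))$ has law $\pi_0$ and is independent of $\zeta$. We write $\bE_E$ for its expectation given $E$. It produces a new environment $\hat\kappa$ through
\begin{equation}\label{eq:out}
\bE\,\rho_{ab}(t)\overline{\rho_{ab}(s)}=\hat\kappa_{ab1}(t,s),\qquad\big(\bE\,\Pi\chi(t,s)v\big)_{ab}=\ii\,\hat\kappa_{ab2}(t,s)\,v_{ab}.
\end{equation}
The mean response has this diagonal form because it commutes with $\bbU$. We measure environments in a strong and in a weak norm:
\begin{gather*}
\|\kappa\|_t:=\max_\nu\sup_{s\le t}\,(1+t-s)^5|\kappa_\nu(t,s)|,\\
[\kappa]:=\max_\nu\sup_{t\le t_*}\int_0^t(1+t-s)^3|\kappa_\nu(t,s)|\dd s .
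\end{gather*}
If $[\kappa]\le B$ then $\|\lambda^2R\|_1\le TB$, so Lemma~\ref{lem:smooth} gives bounds that are uniform in $\lambda$ and $\zeta$.

The next two proofs use the rotating frame $\sigma(t):=e^{\ii Et}\rho(t)e^{-\ii Et}$. The spin $\sigma$ is the Gaussian spin with levels equal to zero, in the environment
\begin{equation}\label{eq:mod}
\kappa^E_\nu(t,s):=e^{\ii\omega_\nu(E)(t-s)}\kappa_\nu(t,s).
\end{equation}
We denote by $\zeta^E$, $R^E$ and $\chi^E$ its noise, memory kernel and response.

\begin{lemma}\label{lem:decay}
If $[\kappa]\le B$, then for every $t\le t_*$
\[
\|\hat\kappa\|_t\,\le\,C\Big(1+\lambda^2\int_0^t\|\kappa\|_{t'}\dd t'\Big).
\]
\end{lemma}

\begin{proof}
Fix $(t,s)\in\Delta$ and $\nu\in\{ab1,ab2\}$. Then $\hat\kappa_\nu(t,s)$ is the integral over $\rho(0)$ of
\begin{equation}\label{eq:osc}
\int e^{-\ii\omega_{ab}(E)(t-s)}W(E)F(E)\dd E,\qquad F(E):=\bE\,\Phi(\lambda\zeta^E,\lambda^2R^E).
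\end{equation}
Here $W:=g\,f_0(\cdot,x(0))\in C_c^\infty$, the expectation is over the noise only, and $\Phi$ is either $\sigma_{ab}(t)\overline{\sigma_{ab}(s)}$ or a matrix element of $\chi^E(t,s)$. By Lemma~\ref{lem:smooth}, all the derivatives of $\Phi$ are bounded. By causality $\Phi$ depends only on the data up to time $t$. Since \eqref{eq:osc} is bounded, it suffices to bound its product with $(t-s)^5$.

Write $\partial:=\partial/\partial E_a$. Differentiating $\zeta^E_{a'b'}(t')=e^{\ii\omega_{a'b'}t'}\zeta_{a'b'}(t')$ and using Gaussian integration by parts gives
\begin{equation}\label{eq:price}
\partial\,\bE\Phi=\lambda^2\sum_{K}\iint_{s'\le t'\le t}\partial K^E(t',s')\ \bE\,\Phi_{K,t',s'}\dd s'\dd t' .
\end{equation}
In this sum $K^E$ runs over the kernels $\kappa^E_{\nu'}$ and their complex conjugates. The functional $\Phi_{K,t',s'}$ is an entry of the kernel of $D_u^2\Phi$ if $K$ is a covariance, and of $D_Q\Phi$ otherwise. It again has bounded derivatives, so \eqref{eq:price} can be iterated. Thus $\partial^5(WF)$ is a finite sum of terms
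\begin{equation}\label{eq:terms}
\partial^{j_0}W\ \lambda^{2\ell}\int\Big(\prod_{r=1}^\ell\partial^{j_r}K_r^E(t_r,s_r)\Big)\,\bE\,\Phi_{K_1,t_1,s_1,\dots,K_\ell,t_\ell,s_\ell}\prod_{r=1}^\ell\dd s_r\dd t_r,
\end{equation}
with $j_0+\dots+j_\ell=5$ and $j_r\ge1$ for $r\ge1$. We integrate by parts five times in \eqref{eq:osc} and bound the contribution of each term.

By \eqref{eq:mod} we have $|\partial^jK^E(t',s')|\le(t'-s')^j|K(t',s')|$. If $j_r\le3$ for all $r\ge1$, then \eqref{eq:terms} is bounded by $C(TB)^\ell$ and supported in $\supp g$, which is enough.

Otherwise one of the kernels carries $j\in\{4,5\}$ derivatives. There is then at most one other kernel, and it carries one derivative. If the term is not zero, it has the form
\[
\lambda^2\iint_{s'\le t'\le t}(t'-s')^jK(t',s')\,e^{\pm\ii E_a(t'-s')}\,\Psi(E;t',s')\dd s'\dd t',
\]
with $\Psi$ supported in $\{E\in\supp g\}$. When $\Psi$ is differentiated twice by means of \eqref{eq:price}, no kernel in it receives more than three derivatives. Hence $\Psi$ and $\partial^2\Psi$ are bounded by $C$, and two integrations by parts give
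\[
\Big|\int e^{-\ii\omega_{ab}(E)(t-s)\pm\ii E_a(t'-s')}\,\Psi\dd E\Big|\le\frac{C}{1+|(t-s)\mp(t'-s')|^2}.
\]
The integral of the right side in $s'$ is at most $C$, and $(t'-s')^j|K(t',s')|\le\|\kappa\|_{t'}$. So this term contributes at most $C\lambda^2\int_0^t\|\kappa\|_{t'}\dd t'$.
\end{proof}

\begin{lemma}\label{lem:aver}
Assume $[\kappa]\le B$ and set $A^\kappa_\nu(t,\omega):=2\re\int_0^te^{\ii\omega(t-s)}\kappa_\nu(t,s)\dd s$. For smooth invariant $\varphi$, the Gaussian spin satisfies
\begin{gather}
\frac{\mathrm d}{\mathrm dt}\bE_E\,\varphi(\rho(t))=\lambda^2\sum_\nu A^\kappa_\nu\big(t,\omega_\nu(E)\big)\,\bE_E\,L_\nu\varphi(\rho(t))+O\big(\lambda^3\|\varphi\|_{C^2}\big),\label{eq:aver1}\\
\hat\kappa_\nu(t,s)=\int e^{-\ii\omega_\nu(E)(t-s)}\,\bE_E\,m_\nu(\rho(t))\,g(E)\dd E+O\big(\lambda(t-s)\big).\label{eq:aver2}
\end{gather}
\end{lemma}

\begin{proof}
We have $\bE_E|h(t)|\le C\lambda$, and $\chi^E$ is bounded. Equations \eqref{eq:one} and \eqref{eq:lin}, in the rotating frame, give for $|v|\le1$
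\begin{equation}\label{eq:slow}
\bE_E|\sigma(t)-\sigma(s)|+\bE_E\big|\chi^E(t,s)v+\ii[v,\sigma(t)]\big|\le C\lambda(t-s).
\end{equation}
Together with $|\sigma_{ab}|^2=m_{ab1}$ and $V_{ab}\sigma_{ab}=\ii m_{ab2}$, this proves \eqref{eq:aver2}.

Next, $\varphi(\rho)=\varphi(\sigma)$ has time derivative
\[
2\re\sum_{a<b}\Big(\lambda\zeta^E_{ab}(t)+\ii\lambda^2\int_0^t\kappa^E_{ab2}(t,s)\sigma_{ab}(s)\dd s\Big)V_{ab}\varphi(\sigma(t)).
\]
Gaussian integration by parts and \eqref{eq:slow} show that the expectation of $\lambda\zeta^E_{ab}(t)V_{ab}\varphi(\sigma(t))$ is
\[
\lambda^2\int_0^t\kappa^E_{ab1}(t,s)\Big(\bE_E\,V_{ba}V_{ab}\varphi(\sigma(t))+O\big(\lambda(t-s)\|\varphi\|_{C^2}\big)\Big)\dd s .
\]
In the memory term we replace $\sigma_{ab}(s)$ by $\sigma_{ab}(t)$, with an error of the same size. Now \eqref{eq:VL} and $[\kappa]\le B$ give \eqref{eq:aver1}.
\end{proof}

\subsection{The dynamics on a tree}
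Define the reference environments
\[
\bar\kappa^k_\nu(t,s):=\int e^{-\ii\omega_\nu(E)(t-s)}M^k_\nu(\lambda^2t,E)\,g(E)\dd E .
\]
By Lemma~\ref{lem:picard} there is $B_0$ such that $\|\bar\kappa^k\|_t\le B_0$, and hence $[\bar\kappa^k]\le B_0$, for all $k$, $n$ and $t$. From now on $B:=B_0+1$.

Consider a Galton-Watson tree with Poisson$(d)$ offspring, cut at height $k$, whose vertices have independent initial data of law $\pi_0$. We write $\bbE^k$ for the expectation, and $\bbE^k_E$ for the expectation given the levels of the root. Run \eqref{eq:dyn} on this tree, with an additional field $u\in L^1([0,t_*];\bbH_0)$ acting on the root. Let $\rho[u]$ be the trajectory of the root and let $\chi[u]$ be its response. Given a constant $\Lambda$, we call the marked tree \emph{regular} if, for all $u$ and $u'$,
\[
\sup_\Delta|\chi[u]|\le\Lambda,\qquad\sup_\Delta|\chi[u]-\chi[u']|\le\Lambda\|u-u'\|_1 .
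\]
Let $\varrho_k$ be the probability that the tree is not regular. Define the environment $\kappa^k$ as in \eqref{eq:out}, using $\rho[0]$, $\chi[0]$ and the expectation $\bbE^k[\ind_{\rm regular}\,\cdot\,]$.

Regularity is preserved by the action of $\bbU$. Hence $\ind_{\rm regular}\Pi\rho[0]$ is centered and has the same covariance as the process $\zeta$ defined by $\kappa^k$. For the same reason, the mean of $\ind_{\rm regular}\Pi\chi[0]$ is the kernel $R$ defined by $\kappa^k$. We set
\[
\eta:=d^{-1/2}\lambda^{-3},\qquad\text{so that}\quad d\eps^3t_*^3=T^3\eta\quad\text{and}\quad\eta=o(\lambda^{10}).
\]

\begin{lemma}\label{lem:step}
There is $\Lambda$, depending only on $B$ and $T$, such that $\varrho_0=0$ and the following holds for large $n$ and every $k$. If $[\kappa^k]\le B$, then
\[
\varrho_{k+1}\le\varrho':=d\varrho_k+Ce^{-cd\lambda^4}.
\]
Moreover the Gaussian spin in the environment $\kappa^k$ satisfies, for all $E$, $t$ and smooth $\varphi$,
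\begin{gather*}
\sup_\Delta|\kappa^{k+1}-\hat\kappa^k|\le C(\eta+\varrho'),\\
\big|\bbE^{k+1}_E\varphi(\rho[0](t))-\bE_E\,\varphi(\rho(t))\big|\le C(\eta+\varrho')\|\varphi\|_{C^3}.
\end{gather*}
\end{lemma}

\begin{proof}
Take a tree of height $k+1$. Let $\rho_j[\cdot]$ and $\chi_j[\cdot]$ be the maps attached to the subtrees of the children $j$ of the root. When the root has trajectory $\rho$, it feels the field
\[
h=u+\eps\sum_j\Pi\rho_j[\eps\Pi\rho].
\]
Its response solves \eqref{eq:lin} with the kernel $Q_\rho:=\eps^2\sum_j\Pi\chi_j[\eps\Pi\rho]$. Let $R$ be defined by $\kappa^k$ and put
\[
Y:=\sum_{j\ \rm regular}\Pi\chi_j[0]-dR .
\]
Let $G$ be the event that there are at most $2d$ children, that all their subtrees are regular, and that $\eps^2\|Y\|_1\le1$. It does not depend on the data of the root.

\emph{The tree is regular on $G$.} For any paths $\rho,\rho'$ in the unit ball of $\bbH$,
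\begin{equation}\label{eq:QLip}
\|Q_\rho-Q_{\rho'}\|_1\le2\Lambda T^3\eta\,\sup|\rho-\rho'| .
\end{equation}
Whatever $\Lambda$ is, $2\Lambda T^3\eta\le1$ for large $n$. Since $Q_0=\lambda^2R+\eps^2Y$, we get $\|Q_\rho\|_1\le TB+2$. So \eqref{eq:gron} bounds $\chi[u]$, and therefore the ratio $\sup|\rho[u]-\rho[u']|/\|u-u'\|_1$. It follows that the fields $h$ and the kernels $Q_\rho$ corresponding to $u$ and $u'$ differ in $L^1$ by at most a constant times $\|u-u'\|_1$. Applying \eqref{eq:gron} to the difference of the two responses gives the second condition of regularity. The constants obtained depend only on $B$ and $T$, and we choose $\Lambda$ to be the largest of them. A tree with no children is covered too, so $\varrho_0=0$.

\emph{The probability of $G$.} For fixed $(t,s)$, $Y(t,s)$ is a centered compound Poisson variable with intensity at most $d$ and jumps bounded by $\Lambda$. Hence $\bbE|Y(t,s)|\le C\sqrt d$, and $\bbE e^{\theta|Y(t,s)|}\le Ce^{Cd\theta^2}$ for $0\le\theta\le1$. By Jensen's inequality the average of $|Y|$ over $\Delta$ satisfies the same exponential bound. If $\eps^2\|Y\|_1>1$, this average exceeds $2d\lambda^2/T^2$. Taking $\theta=c\lambda^2$, we see that this has probability at most $Ce^{-cd\lambda^4}$. The other two conditions fail with probability at most $e^{-cd}+d\varrho_k$. So $\bbP(G^{\rm c})\le\varrho'$.

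\emph{Comparison with the Gaussian spin.} Take no external field, and let $S:=\eps\sum_{j\ \rm regular}\Pi\rho_j[0]$. On $G$, Taylor's formula shows that the root solves \eqref{eq:one} with $Q=\lambda^2R$ and $u=S+e$, where
\[
\|e\|_1+\|Q_\rho-\lambda^2R\|_1\le2\eps^2\|Y\|_1+C\eta .
\]
The right side has mean at most $C\eps^2t_*^2\sqrt d+C\eta\le C\eta$. By Lemma~\ref{lem:smooth}, we may thus replace the trajectory and the response of the root by those of \eqref{eq:one} with $(u,Q)=(S,\lambda^2R)$. The error in the expectations is $O(\eta+\varrho')$.

Finally, the compound Poisson process $S$ and the Gaussian process $\lambda\zeta$ are centered and have the same covariance. Write each as a sum of $N$ independent identically distributed terms, and exchange the terms one at a time. Our observables have bounded third derivatives on $L^1$, and the terms of order one and two cancel. Letting $N\to\infty$, the total error is at most $Cd(\eps t_*)^3\le C\eta$.
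\end{proof}

Set $k_n:=\lceil30T\sqrt d/\lambda\rceil$.

\begin{proposition}\label{prop:tree}
For large $n$, all $k\le k_n$, $\tau\le T$, $E\in\supp g$ and all smooth invariant $\varphi$,
\[
\big|\bbE^k_E\,\varphi\big(\rho[0](\tau/\lambda^2)\big)-\la f^k_\tau,\varphi\ra(E)\big|\le C\lambda^{1/3}\|\varphi\|_{C^3}.
\]
\end{proposition}

\begin{proof}
Let $e^k_\nu(\tau,E)$ be the difference inside the absolute value when $\varphi=m_\nu$, and let $D_k(\tau):=\max_\nu\sup_{\supp g}|e^k_\nu(\tau,\cdot)|$. We prove by induction on $k\le k_n$ that $[\kappa^k]\le B$ and that, with $\tau=\lambda^2t$,
\begin{gather}
\|\kappa^k\|_t\le C_1e^{C_1\tau},\label{eq:H1}\\
\Big|(\kappa^k_\nu-\bar\kappa^k_\nu)(t,s)-\int e^{-\ii\omega_\nu(E)(t-s)}e^k_\nu(\tau,E)g(E)\dd E\Big|\le C_2\lambda(1+t-s),\label{eq:H2}\\
D_k(\tau)\le C_3\lambda^{1/3}e^{C_3\tau}.\label{eq:H3}
\end{gather}
The constants $C_1\ge B_0$, $C_2$ and $C_3$ are chosen in this order. For $k=0$ the root is free, so $\kappa^0=\bar\kappa^0$ and $D_0=0$.

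Assume the claims up to $k<k_n$. Lemma~\ref{lem:step} gives $\varrho'\le C(2d)^{k+1}e^{-cd\lambda^4}$. By \eqref{eq:scaling} we have $k_n\le Cd^{7/13}$ and $d\lambda^4\ge d^{11/13}$. So $\varrho'\le\eta$ for large $n$, and the errors in Lemma~\ref{lem:step} are $o(\lambda^{10})$.

Since $(1+t_*)^5\le C\lambda^{-10}$, Lemma~\ref{lem:decay} and \eqref{eq:H1} give $\|\kappa^{k+1}\|_t\le Ce^{C_1\tau}+1$, where $C$ does not depend on $C_1$. So \eqref{eq:H1} holds for $k+1$ if $C_1\ge C+1$. The bound \eqref{eq:H2} for $k+1$ follows from \eqref{eq:aver2} and Lemma~\ref{lem:step}.

For \eqref{eq:H3} we first compare the coefficients. Let $\ell:=\lambda^{-1/3}$ and $t\ge\ell$. By Fourier inversion, $A^{\bar\kappa^k}_\nu(t,\cdot)=A^k_\nu(\tau,\cdot)+O(1/\ell)$. Inserting the weight $(1-(t-s)/\ell)_+$ in the integrals that define $A_\nu^{\kappa^k}$ and $A_\nu^{\bar\kappa^k}$ changes them by $O(B/\ell)$. By \eqref{eq:H2}, the difference of the weighted integrals is, up to $O(\lambda\ell^2)$, the convolution of $\cT_\nu e^k_\nu(\tau,\cdot)$ with a Fej\'er kernel. This kernel is a probability density, so \eqref{eq:T} gives
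\[
\sup_\omega\big|A^{\kappa^k}_\nu(t,\omega)-A^k_\nu(\tau,\omega)\big|\le CD_k(\tau)+C\lambda^{1/3}.
\]
For $t<\ell$ the left side is at most $C$.

Now apply \eqref{eq:aver1} to the time dependent function $P_{\lambda^2t',\tau}\varphi$, $t'\le t$, where $P$ is the propagator with coefficients $A^k_\nu(\cdot,\omega_\nu(E))$. With \eqref{eq:P} and Lemma~\ref{lem:step} we obtain
\begin{equation}\label{eq:close}
\big|\bbE^{k+1}_E\varphi(\rho[0](t))-\la f^{k+1}_\tau,\varphi\ra(E)\big|\le C\|\varphi\|_{C^3}\Big(\lambda^{1/3}+\int_0^\tau D_k(\tau')\dd\tau'\Big).
\end{equation}
Here $C$ does not depend on $C_3$. Taking $\varphi=m_\nu$ gives \eqref{eq:H3} for $k+1$, if $C_3$ is large enough.

It remains to recover the weak bound. The three estimates for $k+1$ imply
\[
|(\kappa^{k+1}_\nu-\bar\kappa^{k+1}_\nu)(t,s)|\le C\min\big\{\lambda^{1/3}(1+t-s),\ (1+t-s)^{-5}\big\}.
\]
Thus $[\kappa^{k+1}-\bar\kappa^{k+1}]\to0$, uniformly in $k$, and $[\kappa^{k+1}]\le B_0+1=B$ for large $n$. The induction is complete, and \eqref{eq:close} with \eqref{eq:H3} gives the statement.
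\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:LLN}]
The first assertion is in Lemma~\ref{lem:picard}. Put $k=k_n$. By \eqref{eq:scaling},
\[
(2d)^{k}=n^{o(1)},\qquad k\log d=o(d),\qquad\sqrt d=o(\log n).
\]

Choose two independent uniform vertices and explore their balls of radius $k$. Outside an event of probability $C(2d)^{k+1}e^{-cd}$, all the degrees met are at most $2d$, so only $n^{o(1)}$ vertices are discovered. Their labels form a uniform sample without replacement. The usual coupling of the exploration with a branching process therefore identifies the two balls with two independent Galton-Watson trees of height $k$, up to a further event of probability $n^{-1+o(1)}$. The marks of these trees are independent, with law the initial empirical measure. By \eqref{eq:init} they can be coupled to independent marks of law $\pi_0$, in such a way that the sum of the distances has mean $n^{-\delta+o(1)}$.

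Consider two solutions of \eqref{eq:dyn} and a vertex $i$ that has the same neighbors in both. As in \eqref{eq:gron}, their difference $y^i$ satisfies
\[
\frac{\mathrm d}{\mathrm dt}|y^i|\le2|E^i-\tilde E^i|+2\eps\sum_{j}\xi_{i,j}|y^j| .
\]
We use this twice, on the event that the degrees are at most $2d$. First, deleting the graph outside a ball changes the trajectory of its center by at most
\[
2\,\frac{(4\eps dt_*)^k}{k!}\le2\Big(\frac{4e}{30}\Big)^k\le2e^{-k}.
\]
Second, changing the marks in the ball changes that trajectory by at most $(1+2t_*)e^{4\eps dt_*}=n^{o(1)}$ times the largest change of a mark.

All these errors are $O(e^{-\sqrt d})$. Let $F(E,x)$ be a polynomial. Using one ball for the first moment and two for the second, we get for every $\tau\le T$
\[
\bbE\Big|\int F\dd\mu^n_\tau-\bbE^kF\big(E,\rho[0](\tau/\lambda^2)\big)\Big|^2\le C_Fe^{-\sqrt d}.
\]
By Proposition~\ref{prop:tree} and Lemma~\ref{lem:picard}, the expectation on the tree converges to $\int F\dd\mu_\tau$, uniformly in $\tau\le T$.

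Apply Chebyshev's inequality at the points of a grid of mesh $1/d$ in $[0,t_*]$. There are at most $Cd^2$ of them, so the convergence holds at all of them simultaneously. With probability tending to one the degrees sum to at most $2nd$. In that case $\int F\dd\mu^n_\tau$ varies by at most $C_F\eps$ between grid points. Hence $\sup_{\tau\le T}|\int F\dd(\mu^n_\tau-\mu_\tau)|\to0$ in probability. Since $\supp g\times\Sigma$ is compact and polynomials are dense in the continuous functions, the theorem follows.
\end{proof}

\section{Thermalization: proofs}\label{sec:gibbs}

Theorem~\ref{th:gibbs} rests on an entropy identity and on two lemmas, which we state now and prove at the end. For $h\in\R^q$ let $\mathsf g_h$ be the probability on $\Sigma$ with density proportional to $e^{h\cdot x}$. For a smooth positive density $f$ and $\theta\in\R$ set
\[
I_{ab}(f,\theta):=\int x_ax_b\,\frac{|\partial_{ab}f-\theta f|^2}{f}\dd x .
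\]

\begin{lemma}\label{lem:local}
For all $K,r>0$ there is $r'>0$ with the following property. Suppose that $\int f\log f\dd x\le K$, and that $|\theta_{ab}|\le K$ and $I_{ab}(f,\theta_{ab})\le r'$ for all $a<b$. Then there is $h\in\R^q$ such that $\dbl(f,\mathsf g_h)\le r$ and $|\theta_{ab}-(h_a-h_b)|\le r$ for all $a<b$.
\end{lemma}

\begin{lemma}\label{lem:affine}
Let $(Y,Z)$ have a continuous density on $\R^2$ whose positivity set is convex. Let $u_j,v_j,w_j$ be measurable functions on $\R$. Suppose that the sequences $u_j(Y)$ and $v_j(Z)$ are tight and that
\[
u_j(Y)+v_j(Z)-w_j(Y+Z)\to0\quad\text{in probability}.
\]
Then, along a subsequence, the three terms converge in probability to affine functions of $Y$, $Z$ and $Y+Z$ respectively, with a common slope.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:gibbs}]
We view $E$ as a random variable with density $g$, and we evaluate $A_\nu$ at $\omega_\nu(E)$. By the definition of the coefficients, for every bounded function $\psi$,
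\begin{equation}\label{eq:shell}
\int\psi(\omega_{ab}(E))\big(A_{ab1}\la f_\tau,m_{ab2}\ra-A_{ab2}\la f_\tau,m_{ab1}\ra\big)g(E)\dd E=0 .
\end{equation}
For $\varphi=h\cdot x$ we have $L_{ab1}\varphi=-(h_a-h_b)m_{ab2}$ and $L_{ab2}\varphi=(h_a-h_b)m_{ab1}$. Taking $h$ constant, and then $h=E$, we see from \eqref{eq:weak} and \eqref{eq:shell} that the means of $x$ and $E\cdot x$ are conserved.

Let $\theta_{ab}:=A_{ab2}/A_{ab1}$, a function of $\tau$ and $\omega_{ab}$ that is defined almost surely. We have $\int x_ax_b\partial_{ab}f\dd x=\la f,m_{ab2}\ra$. Using this, and \eqref{eq:shell} with $\psi=\theta_{ab}$, we obtain the entropy identity
\begin{equation}\label{eq:H}
\frac{\mathrm d}{\mathrm d\tau}\iint f_\tau\log f_\tau\dd x\,g\dd E=-\sum_{a<b}\int A_{ab1}\,I_{ab}\big(f_\tau(E,\cdot),\theta_{ab}\big)\,g\dd E .
\end{equation}
The entropy is nonnegative, so the right side is integrable on $[0,\infty)$.

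Let $\tau_j\to\infty$. By \eqref{eq:weak}, $\tau\mapsto\mu_\tau$ is uniformly continuous for $\dbl$. So, moving $\tau_j$ by $o(1)$, we may assume that the right side of \eqref{eq:H} tends to zero along $\tau_j$. From now on all quantities are taken at time $\tau_j$.

The entropies $\int f\log f\dd x$ have bounded means, so they are tight. A bound on the entropy gives a positive lower bound on $X:=\la f,m_{ab1}\ra$, hence $1/X$ is tight. Let $\bar X$ be the conditional expectation of $X$ given $\omega_{ab}$. Then $1/\bar X$ is tight too, because
\[
\mathrm{Prob}(\bar X<r^2)\le\mathrm{Prob}(X<r)+r .
\]
Now $A_{ab1}$ is $2\pi\bar X$ times the density of $\omega_{ab}$, and $|\theta_{ab}|\le1/\bar X$. So $1/A_{ab1}$ and $\theta_{ab}$ are tight, and $I_{ab}\to0$ in probability.

Put $\theta_{ba}(\omega):=-\theta_{ab}(-\omega)$. Lemma~\ref{lem:local} gives, for distinct $a,b,c$,
\[
\theta_{ab}(\omega_{ab})+\theta_{bc}(\omega_{bc})-\theta_{ac}(\omega_{ab}+\omega_{bc})\to0\quad\text{in probability}.
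\]
Since $q\ge3$, every pair belongs to such a triple. By Lemma~\ref{lem:affine}, along a subsequence all the $\theta_{ab}$ converge to affine functions with the same slope $-\beta$. The displayed relation forces their constant terms to have the form $\gamma_a-\gamma_b$. By Lemma~\ref{lem:local} again, $f(E,\cdot)\to\mathsf g_{\gamma-\beta E}$ in probability. That is, $\mu_{\tau_j}\to\mu^{\beta,\gamma}$ along the subsequence.

This limit gives to $x$ and $E\cdot x$ the same means as $\mu_0$. For two measures $\mu^{\beta,\gamma}$ and $\mu^{\beta',\gamma'}$, the sum of the two relative entropies is
\[
\int\big((\beta'-\beta)E\cdot x+(\gamma-\gamma')\cdot x\big)\dd(\mu^{\beta,\gamma}-\mu^{\beta',\gamma'}),
\]
which vanishes when the means agree. So the limit does not depend on the sequence $\tau_j$. The last assertion follows from Theorem~\ref{th:LLN}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
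Suppose that the statement fails, and take a sequence of counterexamples with $r'\to0$. The entropy bound gives uniform integrability. So, along a subsequence, the densities converge weakly in $L^1$ to a probability density $f$, and the numbers $\theta_{ab}$ converge. By the Cauchy-Schwarz inequality, $\int x_ax_b|\partial_{ab}f-\theta f|\dd x\le I_{ab}(f,\theta)^{1/2}$ along the sequence. The limit therefore satisfies $\partial_{ab}f=\theta_{ab}f$, as a distribution in the interior of $\Sigma$. The fields $\partial_{ab}$ span the tangent space and $\partial_{ab}+\partial_{bc}=\partial_{ac}$. Hence $\theta_{ab}=h_a-h_b$ for some $h$, and $f=\mathsf g_h$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:affine}]
Let $U$ be the positivity set. On compact subsets of $U$ we may use Lebesgue measure in place of the law of $(Y,Z)$. Fix $(y_0,z_0)\in U$, and $r>0$ such that the closed square of half side $5r$ around this point lies in $U$. With $e_j(y,z):=u_j(y)+v_j(z)-w_j(y+z)$ we have
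\begin{multline*}
u_j(y+2h)-2u_j(y+h)+u_j(y)\\
=e_j(y+2h,z)-e_j(y+h,z+h)-e_j(y+h,z)+e_j(y,z+h).
\end{multline*}
Each term on the right tends to zero in measure in $(y,z,h)$. So the second differences of $u_j$ tend to zero in measure on $\{|y-y_0|\le2r,\ 0\le h\le r\}$.

Fix an integer $\ell$. Let $y$ be uniform in $[y_0-r,y_0+r]$ and let $h$ be independent and uniform in $[0,r/\ell]$. Summing second differences gives
\[
u_j(y+h)-u_j(y)-\frac{u_j(y+\ell h)-u_j(y)}{\ell}\to0\quad\text{in probability}.
\]
The numerator is tight, and its law does not depend on $\ell$. So, for $\ell$ large and then $j$ large, $\arctan u_j$ is arbitrarily close in $L^1([y_0-r,y_0+r])$ to its moving average over the length $r/\ell$. For fixed $\ell$ these averages are bounded and uniformly Lipschitz. Therefore $(\arctan u_j)$ is precompact in $L^1$, and by tightness $(u_j)$ is precompact for convergence in measure near $y_0$.

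The same argument applies to $v_j$. By a diagonal extraction, $u_j$, $v_j$ and then $w_j$ converge locally in measure. The limits satisfy $u(y)+v(z)=w(y+z)$ almost everywhere in $U$.

Choose $K$ such that $|v|\le K$ on nine tenths of $[z_0-r,z_0+r]$ and $|w|\le K$ on nine tenths of $[y_0+z_0-2r,y_0+z_0+2r]$. For almost every $y\in[y_0-r,y_0+r]$ there is then a $z$ for which the equation holds and $|v(z)|,|w(y+z)|\le K$. So $u$ is locally essentially bounded, and the same is true of $v$ and $w$. We may thus differentiate the equation in the sense of distributions, which gives $w''=0$ and $u'=v'=w'$. As $U$ is convex, the three functions are affine, with a common slope.
\end{proof}

\end{document}
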